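# Braid groups in mapping class groups: rigidity in the optimal exponential range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible homomorphisms $B_n\to\mathrm{Mod}(S)$ when $|\chi(S)|\le c\,2^n/n$. They are cyclic or come from the curves $y^k=\prod(x-x_i)$. The previous classification stopped below genus $n-2$, and our statement fails at $|\chi(S)|=(n-4)2^{n-2}$. In the same range we describe the pieces of reducible homomorphisms and the holomorphic families of curves over configuration space. A main ingredient is a structure theorem for subgroups of $B_n$ of index at most $c\,2^n/\sqrt n$.

## 1. Introduction

Throughout, $S$ is a connected oriented surface of finite type, without boundary, with $\chi(S)<0$. Elements of $\mathrm{Mod}(S)$ may permute punctures. The braid group $B_n$ is the mapping class group of a disk $D$ with $n$ marked points, and $B_n'$ is its commutator subgroup. A homomorphism to $\mathrm{Mod}(S)$ is *irreducible* if its image preserves no nonempty multicurve.

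The *Burau cover* $\widetilde D\to D$ of degree $k\ge1$ is the cyclic cover with monodromy $1\in\mathbb Z/k$ about every marked point. The $n$ points above the marked points are either all punctures or all ordinary points, the latter only if $k\ge2$. Lifting braids so as to fix the boundary gives a homomorphism $\beta$. A *Burau surface* is obtained by capping each boundary circle of $\widetilde D$ with a disk or a once-punctured disk.

Ghaswala and McLeay [GM] proved that the Burau covers are the only nontrivial finite regular covers of bordered surfaces to which all mapping classes lift fixing the boundary. They asked for a classification of the embeddings of braid groups in mapping class groups. This is the braid case of Mirzakhani's expectation that such homomorphisms come from manipulations of surfaces (see [CM]).

The best previous results are the following.

- Castel [Ca] classified homomorphisms from $B_n$ to pure mapping class groups of genus $g\le n/2$, for $n\ge6$.
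- Chen and Mukherjea [CM] reached $g\le2\lfloor n/2\rfloor-3$, for $n\ge26$. Only $k=2$ occurs in this range. Chen and Salter [CS] deduced the corresponding holomorphic statement.
- De Pool, Huxford, Minahan and Schillewaert [DHMS] classified the irreducible homomorphisms $B_n\to B_m$ for $n\ge5$ and all $m$. Here the target has genus zero.

Below, $c>0$ is a sufficiently small absolute constant.

**Theorem A.** *Let $|\chi(S)|\le c\,2^n/n$, and let $\rho:B_n\to\mathrm{Mod}(S)$ be irreducible with noncyclic image. Then a homeomorphism, possibly orientation-reversing, identifies $S$ with a Burau surface so that*
$$\rho(\sigma_i)=z\,\beta(\sigma_i)\qquad(1\le i<n).$$
*Here $z$ is periodic and commutes with $\beta(B_n)$. If $S$ is closed, $z$ is a deck transformation.*

The range is optimal up to a factor $O(n^2)$. To see this, take the cover of the sphere with group $(\mathbb Z/2)^n/\langle(1,\dots,1)\rangle$ and monodromy $e_i$ about the $i$th point. It has $|\chi|=(n-4)2^{n-2}$. Every braid has a unique lift fixing a chosen point above $\infty$. The resulting action contains pseudo-Anosov classes, so it is irreducible. A power of $\sigma_1$ acts as a multitwist about $2^{n-3}$ distinct curves, whereas Theorem A allows at most two.

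**Corollary B.** *Consider a non-isotrivial holomorphic family of compact Riemann surfaces of genus $g\ge2$ over the space of monic squarefree polynomials $p$ of degree $n$. If $2g-2\le c\,2^n/n$, there is a $k$ such that the fibre over every $p$ is the smooth projective model of $y^k=p(x)$.*

**Theorem C.** *Let $|\chi(S)|\le c\,2^n/n$, and let $\rho:B_n\to\mathrm{Mod}(S)$ be any homomorphism. Let $Q$ be a component of $S$ cut along the canonical reduction system of $\rho(B_n')$. There is a set $L$ of fewer than $n/2$ marked points, with $\binom n{|L|}\le|\chi(S)|$, that has the following property.*

*Let $W$ be a disk containing exactly the other marked points, with braid group $B_W$. Then $B_W'$ preserves $Q$. It acts on $Q$ by $\beta$ on finitely many (possibly zero) disjointly embedded Burau covers of $W$, and by the identity elsewhere.*

The proofs need information about finite actions of $B_n$. Artin and Lin [Li] classified transitive actions of degree up to $2n$. We prove the following.

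**Theorem D.** *For every subgroup $H\le B_n$ of index at most $c\,2^n/\sqrt n$, there is a set $I$ of more than $n/2$ marked points such that $\sigma_a\sigma_b^{-1}\in H$ for all half twists $\sigma_a,\sigma_b$ about arcs with endpoints in $I$.*

The stabilizer of an $n/2$-element set of points shows that this is optimal up to the constant.

A short variant of our arguments also applies to mapping class groups. De Pool [DP] proved that nontrivial homomorphisms from a pure mapping class group of genus $g\ge4$ to one of genus at most $6\cdot2^{g-4}$ are induced by *multi-embeddings*, that is, finite families of disjoint embeddings. He also showed that this fails in genus $(g-1)4^g+1$. We reach the correct exponent.

**Theorem E.** *If $\Sigma$ is a finite-type surface of genus $g\ge7$ and $|\chi(S)|\le4^{g-5}$, then every nontrivial homomorphism $\mathrm{PMod}(\Sigma)\to\mathrm{Mod}(S)$ is induced by a multi-embedding.*

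Our bounds count punctures as well as genus. The constant $c$ is tiny and is not optimized, so Theorems A, C and D concern large $n$. Theorem C does not describe the action of the strands in $L$ or how the pieces are glued.

**Method.** Call an action *local* if the commutator subgroups of disjoint five-point disks have disjoint supports. Section 4 shows, with no bound on the genus, that irreducible local actions are Burau. Section 5 uses Theorem D to show that small irreducible actions are local. The use of reduction systems and perfect subgroups follows [AS, Ca, CM]. The counting in Section 3 was suggested by the braided de Finetti theorem of Gohm and Köstler [GK].

## 2. Preliminaries

### 2.1 Braids in subsurfaces

A *region* is a compact connected subsurface $Y\subset D$ whose boundary avoids the marked points. Write $|Y|$ for its number of marked points. The group $\pi_1(Y)$ ignores the marked points. An *$m$-disk* is a disk with $m$ marked points. For a set $K$ of marked points, $Y-K$ is $Y$ with small disks about $K$ removed. An *arc* in $Y$ joins two distinct marked points. Define:

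- $\mathrm{Br}(Y)\le B_n$, the group of motions of the marked points of $Y$ inside $Y$;
- $G(Y)$, the subgroup generated by the half twists $\sigma_a$ about arcs in $Y$;
- $A(Y)=G(Y)\cap B_n'$, which is generated by the elements $\sigma_a\sigma_b^{-1}$.

All these half twists are conjugate in $\mathrm{Br}(Y)$. For a disk $W$ we have $G(W)=B_W$ and $A(W)=B_W'$.

**Lemma 1.** *Let $|Y|\ge3$.*

*(a) Let $W\subset Y$ be a disk containing all the marked points of $Y$. Let $e_1,\dots,e_q$ be arcs that each leave $W$ once, along disjoint paths. If $W\cup\bigcup e_i$ carries $\pi_1(Y)$, then $B_W$ and the $\sigma_{e_i}$ generate $G(Y)$. In particular, $G(Y)$ is generated by the edges of any connected embedded graph of arcs that contains all the marked points and carries $\pi_1(Y)$.*

*(b) Suppose $G(Y_1),\dots,G(Y_r)$ generate $G(Y)$, and each $Y_i$ with $i>1$ shares an arc with an earlier $Y_j$. Then the $A(Y_i)$ generate $A(Y)$.*

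*(c) If a region $Z\subset Y$ carries $\pi_1(Y)$ and $|Z|\ge2$, then $\mathrm{Br}(Y)=A(Y)\mathrm{Br}(Z)$. Hence $A(Y)$ is transitive on $m$-disks for $m\le|Y|-2$.*

*(d) If $|Y|\ge5$, then $A(Y)$ is generated by the groups $A(U)$ of $5$-disks $U\subset Y$, and it is perfect.*

*Proof.* (a) (Compare [Se].) Let $Y_i$ be an annular neighbourhood of $W\cup e_i$. Complete $e_i$ inside $W$ to a cycle through all the points. The edges of this cycle generate $\langle B_W,\sigma_{e_i}\rangle$. The rotation of the cycle normalizes this group and, together with $B_W$, generates $\mathrm{Br}(Y_i)$. So the group is normal in $\mathrm{Br}(Y_i)$ and equals $G(Y_i)$.

Let $j\ne i$. By planarity, $\mathrm{Br}(Y_i)$ is generated over $G(Y_i)$ by a point push disjoint from some arc through the band of $Y_j$. Hence $\mathrm{Br}(Y_i)$ conjugates $G(Y_j)$ into $\langle G(Y_i),G(Y_j)\rangle$. The $\mathrm{Br}(Y_i)$ generate $\mathrm{Br}(Y)$, so the $G(Y_i)$ generate a normal subgroup, which must be $G(Y)$. For a graph, take $W$ to be a neighbourhood of a spanning tree.

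(b) If two groups contain a common half twist, the exponent-sum-zero subgroup of their join is generated by their exponent-sum-zero subgroups. Now induct.

(c) Modulo $G(Y)$, pushes of a single point generate $\mathrm{Br}(Y)$. Also $G(Y)=A(Y)\langle\sigma_a\rangle$ for any arc $a$.

(d) Modulo the normal closure of $A(U)$ in $\mathrm{Br}(Y)$, the standard generators of $B_W$ become equal. Their common value is central, since each generating point push can be chosen to commute with one of them. So all half twists become equal. Finally, $B_5'$ is perfect [GL]. ∎

Every later assertion that certain groups generate some $A(Y)$ is an application of (a) and (b).

Suppose $A(Y)$ acts on a set containing $\omega$. Call a set $K$ of marked points of $Y$ *admissible* if $2|K|+5\le|Y|$ and $A(Y-K)$ fixes $\omega$.

**Lemma 2.** *If an admissible set exists, there is a smallest one, called the* label *of $\omega$ in $Y$. If $K$ is this label and $Z\subset Y$ is a region with $2|K\cap Z|+5\le|Z|$, then $K\cap Z$ is the label of $\omega$ in $Z$.*

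*Proof.* Let $K$ be a minimal admissible set. Suppose $K'$ is admissible in $Y$ and $j\in K\setminus K'$. Choose a $3$-disk $V\subset Y-K'$ containing $j$ and two points outside $K$. Then $A(V)$ and $A(Y-K)$ generate $A(Y-(K\setminus\{j\}))$, contradicting minimality. The same argument, with $V\subset Z$, proves the second statement. ∎

### 2.2 Groups acting on surfaces

Actions are by mapping classes. Curves are essential simple closed curves. We represent curves and boundaries of subsurfaces by geodesics. A curve *in* an open subsurface is nonperipheral there. We use the following standard facts [FM, Iv].

**(M1)** By Nielsen realization, a finite subgroup of $\mathrm{Mod}(S)$ has order at most $42|\chi(S)|$. If it fixes a curve or a puncture, it is cyclic or dihedral, and hence trivial if it is perfect. A periodic class that is trivial on a subsurface with $\chi<0$ is trivial.

**(M2)** The centralizer of a pseudo-Anosov class is virtually cyclic. So a perfect group commuting with one has finite image, and a perfect group containing one has finite centralizer. A perfect group that fixes a curve preserves its sides. A perfect group acting by twists about a multicurve acts trivially.

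**(M3)** Every group $G$ acting on $S$ has a canonical reduction system $M(G)$, invariant under the normalizer of $G$ [Iv, Ch. 7]. The stabilizer of each complementary component acts on it either with finite image or with a pseudo-Anosov element. Call components of the second kind *active*. The *pieces* of $G$ are the curves of $M(G)$ and the active components. There are at most $3|\chi(S)|$ pieces, and there is at least one if $G$ has infinite image.

Call a curve *$G$-active* if every curve crossing it has infinite $G$-orbit. These are exactly the curves of $M(G)$ and the curves in active components. A $G$-active curve is active for every larger group. By subsurface projection, a curve in an invariant subsurface is active there if and only if it is active in $S$.

If a group contains a pseudo-Anosov class, so does every infinite normal subgroup of a finite-index subgroup, because its reduction system is empty.

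**(M4)** Let a perfect group $H$ commute with $G$. If $H$ fixes a curve in an active component of $G$, or a boundary curve of that component, then $H$ acts trivially on the component. This follows from (M1) and (M2).

**(M5) Supports.** Let $G$ be perfect. Cut $S$ along the $G$-fixed curves that cross no $G$-fixed curve. Every component is invariant. A component containing a fixed curve is filled by fixed curves, so $G$ acts trivially on it by (M1). The *support* $P(G)$ is the union of the open components on which $G$ acts nontrivially. None of these is a pair of pants.

Twisting about a cutting curve not adjacent to $P(G)$ defines a homomorphism $G\to\mathbb Z$, which vanishes. So elements of $G$ have representatives supported in $P(G)$, and *a curve is fixed by $G$ if and only if it misses $P(G)$*. Consequently supports are monotone in $G$. Also, if each group of one family has support disjoint from that of each group of another family, then the two generated groups have disjoint supports.

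A component of $P(G)$ contains no $G$-fixed essential simple arc. Indeed, a neighbourhood of the arc and the adjacent boundary would supply a fixed curve.

**(M6)** *Suppose $h$ is the identity on a subsurface $F$ with $\chi(F)<0$ and preserves a multicurve $M$. Then $h$ fixes the isotopy class of each oriented arc into which $M$ cuts $\partial F$.*

To see this, lift $h$ so that it fixes the limit set of a lift $\widetilde F$. The lifts of $M$ crossing a boundary line of $\widetilde F$ are ordered like $\mathbb Z$, and $h$ shifts them. One of them separates two limit points that are not endpoints of that line. All its iterates separate the same two points, so the shift is zero.

### 2.3 The centralizer of a Burau action

Let $T$ be a Burau surface for $B_m$, with $m\ge12$. The interior of a Burau cover is one example. For a disk $U$ with $|U|\ge5$, the group $\beta(A(U))$ is supported in the preimage $\widetilde U$. Lifts of pseudo-Anosov braids are pseudo-Anosov on its interior. These subsurfaces fill $T$, so $\beta(B_m')$ contains a pseudo-Anosov class.

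**Lemma 3.** *The centralizer $C$ of $\beta(B_m')$ in the extended mapping class group of $T$ preserves orientation, has order at most $k$, and commutes with $\beta(B_m)$. If the deck group acts on $T$, it equals $C$.*

*Proof.* By (M2), $C$ is finite. For disjoint arcs $a,b$, a power of $\beta(\sigma_a\sigma_b^{-1})$ is a multitwist, positive about the curves associated with $a$ and negative about those associated with $b$. An orientation-reversing element of $C$ would exchange these two sets for every $b$, which is impossible.

Let $U$ and $V$ be the standard disks around the points $1,\dots,6$ and $4,\dots,9$. The group $C$ preserves the supports $\widetilde U$ and $\widetilde V$. Every complementary region of $\partial\widetilde U\cup\partial\widetilde V$ has $\chi<0$, so we may take these boundaries to be geodesic in a $C$-invariant metric.

There are $2k$ crossings. The cyclic order of the four regions at a crossing determines which point of $\partial U\cap\partial V$ lies below it. So $C$ acts on a set of $k$ crossings. It acts freely, since an orientation-preserving isometry that fixes a crossing and its sectors is trivial. Thus $|C|\le k$.

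Finally, let $a$ be disjoint from $U$ and let $z\in C$. The commutator $[z,\beta(\sigma_a)]$ lies in $C$ and is trivial on $\widetilde U$, so it is trivial. ∎

## 3. Subgroups of small index

Put $f(m)=2^m/\sqrt m$. This function is increasing, and $f(m-j)\ge2^{-j}f(m)$. The next result contains Theorem D.

**Theorem 4.** *There is an $\varepsilon>0$ with the following property. Let $|Y|=m$ and let $\mathrm{Br}(Y)$ act on a set. If the orbit of $\omega$ has at most $\varepsilon f(m)$ elements, then $\omega$ has a label in $Y$ of size at most $m/2-100$.*

Fix a base point on the boundary of a region $Y$ with $m$ points. A *based tether* is an isotopy class of embedded paths from the base point to a marked point. A *system* is a list $t_1,\dots,t_m$ of tethers, disjoint away from the base point and listed in their order there.

Suppose $\mathrm{Br}(Y)$ acts transitively on a finite set $\Omega$, and we are given subsets $\Delta_t\subset\Omega$ with $g\Delta_t=\Delta_{gt}$. Fix a system and put $\nu(\omega)=\#\{i:\omega\in\Delta_{t_i}\}$.

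**Lemma 5.** *(i) The values of $\nu$ form an interval of integers.*

*(ii) If $r$ is a value, then $|\Omega|\ge\binom mr$.*

*(iii) If $r$ is the largest value, then $E=\Delta_{t_1}\cap\dots\cap\Delta_{t_r}$ is nonempty, has at most $|\Omega|/\binom mr$ elements, and is invariant under the braid group of an $(m-r)$-disk.*

*Proof.* The group $\mathrm{Br}(Y)$ is generated by the standard half twists and by pushes of one point along loops missing the other tethers. Each generator changes at most one member of the set $\{t_i\}$, so it changes $\nu$ by at most one. This proves (i).

The group is transitive on $j$-tuples of disjoint tethers listed in order. Thus $|\bigcap_{i\in J}\Delta_{t_i}|$ depends only on $|J|$. By inclusion–exclusion, so does the number of $\omega$ with $\{i:\omega\in\Delta_{t_i}\}=J$. This gives (ii) and the count in (iii). For the invariance, use a disk missing $t_1,\dots,t_r$. ∎

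*Proof of Theorem 4.* Let $\Omega$ be the orbit. Choose a disk $W\subset Y$ with $|W|\ge1$ minimizing
$$\mu=|B_W\omega|/f(|W|).$$
Put $w=|W|$ and $O=B_W\omega$. Then $1/f(w)\le\mu\le\varepsilon$, so by taking $\varepsilon$ small we make $w$ and $m$ as large as we wish. Since $\mathrm{Br}(Y)$ is transitive on $j$-disks, we have:

> **(1)** Every nonempty subset of $\Omega$ invariant under the braid group of a $j$-disk has at least $\mu f(j)$ elements.

**Step 1: $B_{w-10}$ is transitive on $O$.** Otherwise there is a $v\ge w-9$ such that $B_v$ is transitive and $B_{v-1}$ is not. The stabilizer of a based tether in $B_v$ is $B_{v-1}$. So a proper nonempty $B_{v-1}$-invariant subset of $O$ defines a family $\Delta_t$.

We have $|O|\le\varepsilon f(w)<\binom v{\lfloor v/2\rfloor}$, so $\nu$ omits the value $\lfloor v/2\rfloor$. After passing to complements if necessary, its maximum $r$ satisfies $1\le r\le v/2$. By (1), the set $E$ has at least $2^{-9-r}|O|$ elements. Therefore
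$$2^{9+r}\ge\binom vr=\prod_{i=0}^{r-1}\frac{v-i}{r-i}\ge2^{r-1}\cdot\frac v2 .$$
This is false for large $w$.

**Step 2: $A(W)$ fixes $\omega$.** The image $G$ of $B_{10}$ in $\mathrm{Sym}(O)$ centralizes a transitive group, so it acts freely. If $G$ is cyclic, then $A(W)$ acts trivially on $O$. Suppose $G$ is not cyclic.

Disjoint $10$-disks give an action of $G^q$ on $O$, where $q=\lfloor w/10\rfloor$. A point stabilizer $H\le G^q$ meets each factor trivially. Let $K_i$ be the $i$th projection of the subgroup of $H$ that is trivial in all coordinates before $i$. Define $K_i'$ in the same way using the coordinates after $i$. Then $|H|=\prod|K_i|=\prod|K_i'|$. Also $[K_i,K_i']=1$, because the corresponding commutators in $H$ lie in the $i$th factor.

By the Chermak–Delgado theorem [Is, §1G], the maximum of $|K||C_G(K)|$ over subgroups $K\le G$ is attained at an abelian normal subgroup $N$. So $|K_i||K_i'|\le|N||G|$, and hence $|O|\ge[G:N]^{q/2}$.

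The group $G'$ is nontrivial and perfect, so $G/N$ is not cyclic. Kolay [Ko] proved that a noncyclic quotient of $B_j$, for $j\ge5$, has order at least $j!$. Thus
$$|O|\ge(10!)^{q/2}\ge2.12^{\,w-9}>2^w,$$
a contradiction.

**Step 3: most tethers are good.** Choose a $2$-disk $W_0\subset W$. Put $Y'=Y-W_0$ and $m'=m-2$, and base the tethers of $Y'$ on $\partial W_0$. Let $W_0+t$ be a disk neighbourhood of $W_0\cup t$. In the orbit $\mathrm{Br}(Y')\omega$, let $\Delta_t$ be the fixed set of $A(W_0+t)$. Call $t$ *good* if $\omega\in\Delta_t$.

By Lemma 5(ii), $\nu$ takes no value within $100$ of $m'/2$. By Step 2, its maximum $r$ is at least $w-2$. Suppose $r\le m'/2$. Then Lemma 5(iii) and (1) give
$$|\Omega|\ge\binom{m'}r\mu f(m'-r)\ge\frac{4^r}{2\sqrt r}\cdot\frac{f(m'-r)}{f(r+2)}\ge\frac{f(m)}{32},$$
a contradiction. Hence $\nu>m'/2+100$ everywhere. Equivalently, every system contains more than $m'/2+100$ good tethers.

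**Step 4: going around the remaining points.** Fix a system. Let $r$ be the number of its good tethers and $K$ the set of endpoints of the others. Then $|K|<m/2-100$. Let $W_1$ be a disk neighbourhood of $W_0$ and the good tethers. By Lemma 1, $A(W_1)$ fixes $\omega$.

View $W_1$ as $W_0$ joined by a path to an $r$-disk $W_2$. In the complement, choose disjoint tethers to the points of $K$ and paths from the base point to the components of $\partial Y$. Cutting $Y'$ along them gives a disk in which the base point appears as several corners. Join the corners to $W_2$ by disjoint paths. Together with $W_1$, these paths carry $\pi_1(Y-K)$.

For each corner, take $r$ tethers that run along its path and into $W_2$. With the tethers to $K$ they form a system, so at least one of the $r$ is good. By Lemma 1, $A(W_1)$ and the groups $A(W_0+t)$ of these good tethers generate $A(Y-K)$. Thus $K$ is admissible. ∎

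## 4. Local actions are Burau

Let $X$ be a region and let $A(X)$ act on $S$. Write $P(Z)$ for the support of $A(Z)$. The action is *local* if $P(U)\cap P(V)=\emptyset$ for all disjoint $5$-disks $U,V\subset X$. By Lemma 1(d) and (M5), the same then holds for all disjoint regions with at least five points.

**Theorem 6.** *Suppose $|X|\ge100$ and the action is local and contains a pseudo-Anosov class. Let $D_0\subset X$ be a disk containing all the marked points. Then $A(D_0)$ acts by $\beta$ on a disjoint union of embedded Burau covers of $D_0$, and by the identity elsewhere. If $X$ is a disk, then $S$ is a Burau surface and the action is $\beta$.*

*Proof.* For a $5$-disk $U$, the group $A(U)$ acts nontrivially and fixes a curve, so it has infinite image. By (M3):

> **(2)** For each marked point $j$, the group $A(X-\{j\})$ fixes no curve.

In Steps 1–5, fix an $m$-disk $W$ in the interior of $X$, with $12\le m\le14$. Let $R$ be a component of $P(W)$, completed by adding its geodesic boundary. We show that $R$ is a Burau cover of $W$.

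For an arc $a\subset W$, choose an arc $b\subset X-W$. The element $\sigma_a\sigma_b^{-1}$ normalizes $A(W)$. It acts trivially on $P(U)$ for any $5$-disk $U\subset W$ missing $a$. Since $A(U)$ normally generates $A(W)$, the set $P(U)$ meets $R$. So the element preserves $R$. Let $s_a$ be its restriction to $R$. By locality, $s_a$ does not depend on $b$.

**Step 1: arc systems.** In this section a *tether* $t$ joins a marked point of $W$ to $\partial W$, with its end free to slide along $\partial W$. Write $W-t$ for the disk left after removing a neighbourhood of $t$. A *probe* for $t$ is a $5$-disk $V\subset X$ meeting $W$ in a neighbourhood of $t$.

Let $\mathcal A_t$ be the finite set of isotopy classes of the arcs of $\partial P(V)\cap R$. By Lemma 1(c), $A(X-W)$ is transitive on probes with a given intersection with $W$. It acts trivially on $R$. So $\mathcal A_t$ depends only on $t$, and $s_a\mathcal A_t=\mathcal A_{\sigma_at}$. We record four properties.

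*(a) If $a$ misses $t$, then $s_a$ fixes each oriented arc of $\mathcal A_t$.* Choose $V$ and $b$ so that $a$, $b$ and $V$ are disjoint, and apply (M6).

*(b) If $t,t'$ are disjoint, then $\mathcal A_t$ and $\mathcal A_{t'}$ do not cross and have no common member.* Disjoint probes give the first statement. A common member would be fixed by $A(W-t)$ and $A(W-t')$. These generate $A(W)$, contradicting (M5).

*(c) A curve of $S$ that lies in $R$ and misses $\mathcal A_t$ is fixed by $A(V)$ for every probe $V$ for $t$.* Otherwise the curve lies in $P(V)$. It is then fixed by $A(X-V)$ and $A(X-W)$. These generate $A(X-\{j\})$, where $j$ is the endpoint of $t$. This contradicts (2).

*(d) Every boundary circle of $R$ meets $\mathcal A_t$.* The group $A(W)$ fixes the circle and is transitive on tethers. So a circle missing one $\mathcal A_t$ misses them all. By (c), it is then fixed by $A(X-W)$ and by the groups of all probes. These generate $A(X)$, a contradiction.

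Choose disjoint tethers $t_i$, $i\in\mathbb Z/m$, in cyclic order. Number them in the direction for which the half twist $\sigma_i$ between consecutive tethers satisfies $\sigma_it_i=t_{i+1}$. Write $\mathcal A_i$ and $s_i$ accordingly.

Represent the arcs by geodesics orthogonal to $\partial R$. By (b), they are pairwise disjoint. By (a) and (d), we can represent $s_i$ by a homeomorphism that fixes pointwise both $\partial R$ and every arc of $\mathcal A_l$ with $l\ne i,i+1$. We use these representatives from now on.

**Step 2: the order of the endpoints.** Let $\ell$ be a boundary line of the universal cover of $R$. Orthogonal geodesics from $\ell$ to other boundary lines are ordered by their feet. The lift of $s_i$ fixing $\ell$ pointwise acts on them and preserves this order.

For a lift $e$ of an arc of $\mathcal A_1$ starting on $\ell$, define $e_i$ for $i\in\mathbb Z$ by $e_1=e$ and $e_{i+1}=s_ie_i$. Let $e'$ be another such lift, possibly equal to $e$. Applying the maps $s_i$ gives two rules.

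- The order of $e_i$ and $e_i'$ does not depend on $i$.
- The order of $e_i$ and $e_j'$ is the same for all $i,j$ with $0<j-i<m$.

For the second rule, note that $s_j$ fixes $e_i$ and advances $e_j'$ when $1\le j-i\le m-2$. Likewise $s_i$ advances $e_i$ and fixes $e_j'$ when $2\le j-i\le m-1$.

Each sequence $(e_i)$ is therefore strictly monotone. It is unbounded because the feet are discrete. By the first rule, all the sequences on $\ell$ move in the same direction. Order $\ell$ so that they increase.

Write $e\sim e'$ if $e_1<e_2'$ and $e_1'<e_2$. This is an equivalence relation: $e_1<e_2'$ and $e_1'<e_2''$ imply $e_1<e_2'<e_3''$, and hence $e_1<e_2''$. Its classes are finite. If $e<e'$ are inequivalent, then $e_2<e_1'$, and hence $e_m<e_1'$.

Passing to $\partial R$, we obtain disjoint intervals $I^u$, indexed by a finite set, that contain all the endpoints. Each $I^u$ contains disjoint subintervals $I_1^u,\dots,I_m^u$ in monotone order. The subinterval $I_i^u$ contains exactly the endpoints of $\mathcal A_i$ that lie in $I^u$, and there is at least one of these.

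Call $u$ *positive* or *negative* according as this order agrees with the boundary orientation or not. Intervals on the same circle have the same sign. For $1\le i<m$, the map $s_i$ takes $\mathcal A_i$ to $\mathcal A_{i+1}$, up to sliding endpoints within the intervals $I^u$.

**Step 3: the branch points.** Take a thin neighbourhood of $\mathcal A_i\cup\bigcup_uI_i^u$. A simple closed curve in it misses $\mathcal A_l$ for all $l\ne i$. If it were essential in $S$, then by (c) it would be fixed by $A(X-\{j\})$, where $j$ is the endpoint of $t_i$. This contradicts (2).

We can therefore fill in the neighbourhood to obtain a union $H_i$ of disks and once-punctured disks. The $H_i$ are pairwise disjoint. After slightly enlarging the intervals, $H_i\cap\partial R=\bigcup_uI_i^u$.

Use the boundary orientation of $R$. The frontier arc of $H_i$ that starts at the initial end of $I_i^u$ finishes at the terminal end of some $I_i^{\pi u}$. Call this arc $x_i^u$. By the last sentence of Step 2, the permutation $\pi$ does not depend on $i$. As classes of paths with ends in the intervals $I^u$, we have, for $1\le i<m$,
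$$s_i(x_i^u)=x_{i+1}^u,\qquad s_i(x_l^u)=x_l^u\quad(l\ne i,i+1).\tag{3}$$

**Step 4: the remaining relation.** For $1\le i<m$, let $N_i$ be the union of $H_i$, $H_{i+1}$ and thin collars of the segments of the $I^u$ between them.

*Claim. The map $s_i$ fixes, up to homotopy relative to endpoints, every path in the closure of $R\setminus N_i$ with endpoints on $\partial R$.*

Let $C$ be a component of this closure that meets $\partial R$. Every interval of $C\cap\partial R$ contains the endpoint of an arc $\alpha\in\mathcal A_{i+2}$, and $\alpha\subset C$.

Put $W'=W-t_i-t_{i+1}$. By locality and (d), the closure of $P(W')\cap R$ misses $\mathcal A_i$, $\mathcal A_{i+1}$ and $\partial R$. So we may assume that it misses $N_i$. Some element of $A(W')$ takes $t_{i+2}$ to $t_{i+3}$, and by (b) it moves $\alpha$. Hence $\alpha$ passes through $P(W')$ and crosses $\partial P(W')$ at least twice.

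In particular, $C$ contains a component of $P(W')$. It is incompressible, since every component of $N_i$ meets $\partial R$. By (c), all curves in $C$ are fixed by $A(X-W')$. So $C$ can be isotoped off $P(X-W')$. Since $\sigma_i\sigma_b^{-1}\in A(X-W')$, the class $s_i$ acts trivially on $\pi_1(C)$ up to conjugation.

Fix a component $\widetilde C$ of the preimage of $C$ in the universal cover. Let $h$ be the lift of $s_i$ that commutes with the stabilizer of $\widetilde C$. Let $\ell$ be a boundary line meeting $\widetilde C$, and let $h'$ be the lift of $s_i$ fixing $\ell$ pointwise.

The map $h'$ fixes a lift $\widetilde\alpha\subset\widetilde C$ of an arc as above. It therefore preserves each of the finitely many lifts of $\partial P(W')$ crossing $\widetilde\alpha$, as a pair of points at infinity. So does $h$. The deck transformation $h^{-1}h'$ thus preserves two distinct axes, and so $h=h'$. Hence $h$ fixes pointwise every boundary line meeting $\widetilde C$. This proves the claim.

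**Step 5: $R$ is a Burau cover.** Suppose $u$ is positive and $\pi u$ is negative. Then $x_1^u$ is a frontier arc of $N_1$, so $s_1$ fixes it. By (3), so do $s_2,\dots,s_{m-1}$. It joins distinct boundary circles, so it is an essential arc fixed by $A(W)$. This contradicts (M5). The sign is therefore constant on each cycle of $\pi$.

Take one cycle and index it by $\mathbb Z/k$, with $\pi u=u+1$. After reversing the orientation of $R$ if necessary, it is positive. Then $x_i^ux_{i+1}^{u+1}$ is a frontier arc of $N_i$, so
$$s_i(x_i^ux_{i+1}^{u+1})=x_i^ux_{i+1}^{u+1}.\tag{4}$$

Let $\Sigma$ be the union of collars of these $k$ intervals $I^u$ and the corresponding component of each $H_i$. By (3), these $m$ components are all punctured or all unpunctured. If $k=1$ they are punctured, since they contain essential arcs.

The disk $W$ is likewise the union of a collar of an interval and neighbourhoods of its $m$ tethers. Lifting this decomposition identifies the Burau cover $\widetilde W$ of degree $k$ with $\Sigma$. The paths $x_i^u$ generate its fundamental groupoid. Equations (3) and (4) are the lifts of Artin's formulas for $\sigma_i$, so $s_i$ acts on these paths as $\beta(\sigma_i)$ does.

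The boundary curves of $\Sigma$ are thus fixed by $A(W)$, so they are inessential or peripheral in $R$. Each runs along part of $\partial R$, so each is parallel to a circle of $\partial R$. Hence $R$ is $\Sigma$ with collars attached, and $s_i=\beta(\sigma_i)$ on its interior.

Doing this for every component of $P(W)$ gives an embedding $\varphi_W$ of a disjoint union of Burau covers of $W$. The given action of $A(W)$ on $S$ differs from the action through $\varphi_W$ by a homomorphism to a group of boundary twists. Since $A(W)$ is perfect, the two actions agree.

**Step 6: gluing.** Choose a $12$-disk $Z\subset D_0$ and disjoint paths $\tau_i$ in $D_0$ from $\partial Z$ to the remaining marked points. Let $Z_i$ and $Z_{ij}$ be neighbourhoods of $Z\cup\tau_i$ and $Z\cup\tau_i\cup\tau_j$.

Let $W$ be one of these disks. By Step 5, each component of $P(W)$ contains exactly one component of $P(Z)$, namely the preimage of $Z$. By Lemma 3 the degrees agree, and after deck transformations and an isotopy, $\varphi_W$ extends $\varphi_Z$.

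By Lemma 3 again, the restriction of $\varphi_{Z_{ij}}$ over $Z_i$ is isotopic to $\varphi_{Z_i}$. The fundamental group of each cover of $Z$ has trivial centralizer in $\pi_1(S)$. So these two maps are homotopic relative to the covers of $Z$.

Let $S'$ be the closure of the complement of the image of $\varphi_Z$. In each cover, the part over a neighbourhood of $\tau_i$ is a disk or punctured disk. Under $\varphi_{Z_i}$, the frontiers of these disks form a system of arcs in $S'$. The embedding $\varphi_{Z_{ij}}$ shows that the systems for $i$ and $j$ can be made disjoint, keeping endpoints fixed.

Give $S'$ a complete nonpositively curved metric with strictly convex boundary. Replace every arc by the geodesic homotopic to it relative to endpoints. All the systems are now simultaneously disjoint. So are the disks they cut off, because these meet $\partial S'$ in disjoint intervals.

We obtain an embedding of a union of Burau covers of $D_0$ whose restriction over each $Z_i$ is isotopic to $\varphi_{Z_i}$. The $A(Z_i)$ generate $A(D_0)$, which proves the first assertion.

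If $X$ is a disk, every boundary circle of the embedded covers is fixed by $A(X)$. So it bounds a disk or once-punctured disk. There is then only one cover, and $S$ is a Burau surface. ∎

## 5. Small irreducible actions are local

For a disk $U$, a *$U$-curve* is an $A(U)$-active curve and a *$U$-piece* is a piece of $A(U)$. Write $M(U)=M(A(U))$.

**Lemma 7.** *Let $A(X)$ act on $S$, with $|X|\ge10$. Suppose that for every $5$-disk $U$, the group $A(U)$ has infinite image and $A(X-U)$ fixes every $U$-curve. Then the action is local.*

*Proof.* Let $U,V$ be disjoint $5$-disks. By (M2), $M(U)\ne\emptyset$. The group $A(V)$ fixes each curve of $M(U)$, so it preserves each complementary component.

Let $Q$ be a component on which $A(V)$ acts nontrivially. By (M4), $Q$ is not active for $A(U)$. By (M1), $A(V)$ has infinite image on $Q$, so $Q$ contains a $V$-curve. The group $A(U)$ fixes this curve and hence preserves $Q$. Its image on $Q$ is finite, and so trivial by (M1).

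The support $P(V)$ lies in the union of such components $Q$, and $P(U)$ misses them. ∎

**Theorem 8.** *Let $|X|=n$. Let $\mathrm{Br}(X)$ act on a possibly disconnected surface $\widehat S$, all of whose components have $\chi<0$, with $|\chi(\widehat S)|\le c\,2^n/n$. Suppose $A(X)$ preserves every component, and acts on the component $S$ nontrivially and with empty canonical reduction system. Then the action on $S$ contains a pseudo-Anosov class and is local.*

*Proof.* We take $c\le\varepsilon/200$.

**Step 1: labels.** The groups $A(U)$ of $5$-disks are conjugate in $A(X)$ and generate it, so they act nontrivially on $S$. Any $q$ commuting nontrivial finite perfect groups generate a group of order at least $60^q$, because the kernel of the product map is central. Since $60^{\lfloor n/5\rfloor}>42|\chi(S)|$, each $A(U)$ has infinite image.

By (M3), $A(X)$ contains a pseudo-Anosov class, and so does $A(X-K)$ whenever $|K|\le n-5$. By (M2), $M(U)\ne\emptyset$.

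The group $\mathrm{Br}(X-U)$ permutes the $U$-pieces of $\widehat S$. So Theorem 4 gives each curve of $M(U)$ a label in $X-U$. By (M4), every $U$-curve has a label in $X-U$, of size at most $(n-5)/2-100$.

Among the labels of all $U$-curves in $S$, for all $5$-disks $U$, choose one of the largest size. Call it $K$ and put $\kappa=|K|$. If $\kappa=0$, Lemma 7 finishes the proof. Assume $\kappa>0$.

Put $Y=X-K$ and $w=n-2\kappa-5\ge200$. For a $5$-disk $U\subset Y$, let $\mathcal C(U)$ be the set of $U$-curves in $S$ with label $K$. We have $g\mathcal C(U)=\mathcal C(gU)$ for $g\in A(Y)$, so all these sets are nonempty.

Let $W\subset Y$ be a $w$-disk containing $U$. A $U$-curve with label $K'$ is also a $W$-curve. By Lemma 2, its label in $X-W$ is $K'\setminus W$. By (M4), all curves in one $W$-piece have the same label in $X-W$. The maximality of $\kappa$ now gives:

> **(5)** Let $U,V\subset W$ be $5$-disks. If a $W$-piece contains a curve of $\mathcal C(V)$, then every $U$-curve in that piece belongs to $\mathcal C(U)$.

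**Step 2: such a piece is a Burau surface.** Let $R$ be the $W$-piece containing some $\gamma\in\mathcal C(V)$, where $V\subset W$.

The translates of $R$ under $\mathrm{Br}(X-W)$ realize all $\binom{2\kappa+5}{\kappa}\ge4^\kappa/(2\sqrt n)$ labels of size $\kappa$. The group $B_W$ commutes with $\mathrm{Br}(X-W)$ and preserves these labels. Hence
$$|B_WR|\le3|\chi(\widehat S)|\cdot\frac{2\sqrt n}{4^\kappa}\le192\,c\,\frac{2^w}{\sqrt n}\le\varepsilon f(w).$$

By Theorem 4, the piece $R$ has a label in $W$. The group $A(W-V)$ fixes $\gamma$, so it preserves $R$. By Lemma 2, the label lies in the set $J$ of the five marked points of $V$. Thus $A(W-J)$ preserves $R$.

Choose a $5$-disk $V'\subset W-V$. Suppose $A(V')$ fixes every curve of $R$; this includes the case where $R$ is a single curve. Then its normal closure $A(W-J)$ fixes $\gamma$. So does $A(Y-V)$. These two groups generate $A(Y-J)$, which contains a pseudo-Anosov class, a contradiction.

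So $R$ is a subsurface on which $A(V')$ acts nontrivially. Since $A(V')$ fixes $\gamma$, its image is infinite, and $R$ contains a $V'$-curve. By (5), $A(W-V')$ fixes that curve and so preserves $R$. The groups $A(W-V)$ and $A(W-V')$ generate $A(W)$, so $A(W)$ preserves $R$. Its image there contains a pseudo-Anosov class, because $R$ is active.

For every $5$-disk $U\subset W$, the group $A(U)$ is conjugate to $A(V')$ in $A(W)$, so it has infinite image on $R$. By (5), $A(W-U)$ fixes every $U$-curve in $R$. Lemma 7 and Theorem 6 now show that $R$ is a Burau surface for $A(W)$.

In particular, the action of $A(U)$ on $R$ is supported in $\widetilde U$. By (5), the curves in $\widetilde U$ and its boundary curves belong to $\mathcal C(U)$. For $g\in A(U)$, the curve $g\gamma$ is homotopic into $\gamma\cup\widetilde U$. This proves:

> **(6)** Let $U,V$ be $5$-disks in a common $w$-disk of $Y$. If a curve $\delta$ crosses no curve of $\mathcal C(U)\cup\mathcal C(V)$, then it crosses no curve of $g\mathcal C(V)$, for any $g\in A(U)$.

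**Step 3: an invariant set of curves.** For a region $Z\subset Y$, let $\mathcal N(Z)$ be the set of curves in $S$ that cross no curve of $\mathcal C(U)$ for any $5$-disk $U\subset Z$. This set is $A(Z)$-invariant.

Write $Y$ as a disk $D_0$, containing all its marked points, with disjoint bands attached. Let $Y_i$ be $D_0$ with the $i$th band, and let $Y_{ij}=Y_i\cup Y_j$.

For $Z=Y_i$ or $Y_{ij}$, draw the following graph on all the marked points. It has a central vertex $v$. For each band it has a cycle of length $30$ through $v$, which crosses the band along an edge farthest from $v$. The cycles meet only at $v$. All other points are leaves joined to $v$ in $D_0$.

Let $\mathcal U$ be the family of disk neighbourhoods of the five-vertex subtrees. It has three properties.

- The groups $A(U)$, for $U\in\mathcal U$, generate $A(Z)$.
- Any two members lie in a neighbourhood of a subtree with at most $70$ vertices, and hence in a $w$-disk of $Y$.
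- Each member uses at most one band.

By (6), the set of curves crossing no curve of $\bigcup_{U\in\mathcal U}\mathcal C(U)$ is $A(Z)$-invariant. Since $A(Z)$ is transitive on $5$-disks, this set equals $\mathcal N(Z)$. The third property then gives
$$\mathcal N(Y_{ij})=\mathcal N(Y_i)\cap\mathcal N(Y_j).$$

Put $\mathcal N=\bigcap_j\mathcal N(Y_j)$. For each $i$ it equals $\bigcap_j\mathcal N(Y_{ij})$, so it is $A(Y_i)$-invariant. Therefore $\mathcal N$ is $A(Y)$-invariant.

**Step 4: the contradiction.** Fix a $5$-disk $U_0\subset D_0$ and a curve $\gamma_0\in\mathcal C(U_0)$. Since $\kappa>0$, some element of $A(X-U_0)$ takes $\gamma_0$ to a $U_0$-curve $\delta\subset S$ whose label is not $K$.

For each $Y_i$, we can choose the family $\mathcal U$ to contain $U_0$. If $\delta$ crossed a curve of $\mathcal C(V)$ with $V\in\mathcal U$, the two curves would lie in the same $W$-piece for a $w$-disk $W\supset U_0\cup V$. This contradicts (5). Thus $\delta\in\mathcal N$.

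So no $A(Y)$-translate of $\delta$ crosses $\gamma_0$. This is impossible, since $A(Y)$ contains a pseudo-Anosov class. ∎

## 6. Proofs of the main results

*Proof of Theorem A.* The multicurve $M(\rho(B_n'))$ is $\rho(B_n)$-invariant, so it is empty. The group $\rho(B_n')$ is nontrivial. Theorems 8 and 6, with $X=D$, identify $S$ with a Burau surface so that $\rho=\beta$ on $B_n'$.

It follows that $z=\rho(\sigma_i)\beta(\sigma_i)^{-1}$ is independent of $i$ and centralizes $\beta(B_n')$. Lemma 3 gives the remaining assertions. ∎

*Proof of Theorem C.* The group $B_n$ permutes the components, of which there are at most $|\chi(S)|$. By Theorem 4, $Q$ has a label $L$ in $D$. Its translates realize all $\binom n{|L|}\ge2^{|L|}$ labels of this size, which gives the stated bound on $L$.

Put $X=D-L$, and let $\widehat S$ be the disjoint union of the translates with label $L$. Then $\mathrm{Br}(X)$ acts on $\widehat S$, the group $A(X)$ preserves each component, and
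$$|\chi(\widehat S)|\le2^{-|L|}|\chi(S)|\le c\,2^{|X|}/|X|.$$

The group $A(X)$ is normal in the stabilizer of $Q$ in $B_n'$. That stabilizer acts on $Q$ with finite image or with a pseudo-Anosov element. Hence $A(X)$ has empty reduction system on $Q$. If it acts trivially, take no covers. Otherwise apply Theorems 8 and 6. ∎

*Proof of Corollary B.* We use three classical facts about non-isotrivial holomorphic families over a Riemann surface of finite type.

- The monodromy group is infinite and irreducible [Sh].
- The monodromy around a puncture has a power that is a possibly empty product of positive twists about disjoint curves. This is stable reduction together with the Picard–Lefschetz formula.
- The family is determined by its monodromy [IS].

Restrict the family to the squarefree locus of a generic line in the space of polynomials. The restriction is non-isotrivial, and by Zariski's theorem its monodromy group is all of $\rho(B_n)$. This group is not cyclic, since otherwise $\rho(\sigma_1)$ would be pseudo-Anosov. So Theorem A applies.

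A power of $\beta(\sigma_1)$ is a nontrivial positive multitwist, so the homeomorphism in Theorem A preserves orientation. On a finite cover of the punctured line, the factor $z$ disappears. There our family has the same monodromy as $y^k=p(x)$, so the two families are isomorphic. The two maps to moduli space thus agree on a dense set, and hence everywhere. ∎

*Proof of Theorem E.* We use two results, both for genus $h\ge3$, where pure mapping class groups are perfect.

- A nontrivial action of a pure mapping class group on a finite set has degree at least $2^{h-1}(2^h-1)$ [BGP].
- A nontrivial homomorphism between pure mapping class groups that sends nonseparating twists to multitwists is induced by a multi-embedding [DP, Theorem 1.4].

By the first, our image is pure. Let $a\subset\Sigma$ be nonseparating. Let $C$ be the image of the pure mapping class group of $\Sigma$ cut along $a$. It is perfect and contains the twist $T_a$ in its centre. By [BGP], $C$ fixes every curve of $M(C)$ and every complementary component $Q$. It suffices to show that $T_a$ is trivial on each $Q$.

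If $C$ has finite image on $Q$, that image is trivial by (M1) and [BGP]. Otherwise $T_a$ is periodic on $Q$, by (M2).

In that case, choose $q=\lfloor(g-1)/3\rfloor\ge2$ disjoint subsurfaces $V_i\subset\Sigma\setminus a$, each of genus three with one boundary circle. Their mapping class groups $G_i$ are conjugate in $C$, and each normally generates $C$. So they act nontrivially on $Q$. By [BGP], a finite simple quotient of $G_i$ has order at least $168$. Since $168^q>42\cdot4^{g-5}$, the $G_i$ have infinite image on $Q$.

Let $H_i$ be the pure mapping class group of the complement of $V_i$. By [BGP], it fixes every curve of $M(G_i)$, which is nonempty by (M2). By (M4), it acts trivially on every piece of $G_i$. In particular, $G_2\subset H_1$ fixes a curve in $Q$.

It follows that $G_2$ has an active component $F\subset Q$. If it did not, we could start at the fixed curve and apply (M1) to successive adjacent components of $Q\setminus M(G_2)$. This would show that $G_2$ acts on $Q$ by multitwists, and hence trivially.

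Now $T_a\in H_2$ is trivial on $F$. Being periodic on $Q$, it is trivial on $Q$. ∎
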